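\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bY}{\boldsymbol Y}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\be}{\boldsymbol e}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title{On small rational points of Ch\^atelet surfaces and conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a conic bundle surface over a number field with at most five singular fibres, for instance a Ch\^atelet surface or a quartic del Pezzo surface containing a conic. Such a surface may violate the Hasse principle. We prove that if it has a rational point, then it has one whose height is bounded by a fixed power of the height of the equation and the discriminant of the field. We also prove weak approximation inside the Brauer--Manin set with a polynomial bound on the height. For conic bundles with any number of singular fibres we obtain a polynomial search bound for points of odd degree, which is an effective version of a theorem of Salberger.
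\end{abstract}

\maketitle

\section{Introduction and notation}

Fix a number field $K$, and integers $0\le e_1\le e_2\le e_3$ of the same parity with positive sum $r$. Consider a ternary quadratic form
$$F(t,\bX)=\sum_{i,j=1}^3 f_{ij}(t)X_iX_j,$$
where $f_{ij}=f_{ji}\in K[t]$ has degree at most $(e_i+e_j)/2$. The symbol $F(t)$ stands for this form and for its matrix, and $F(\infty)$ is made of the coefficients of $t^{(e_i+e_j)/2}$. Assume that $\Delta(t)=\det F(t)$ has $r$ distinct roots. Then $F=0$ defines a smooth projective surface $\X$, fibred in conics over $\PP^1$ with $r$ singular fibres, which contains the open set
$$U=\{(t,x,y): F(t,x,y,1)=0,\ \Delta(t)\neq0\}.$$
Any conic bundle with $r$ singular fibres and no section has this shape, once a smooth fibre is moved to infinity; see \cite[Section 2]{FLS}. Ch\^atelet surfaces have $(e_1,e_2,e_3)=(0,0,4)$, quartic del Pezzo surfaces with a conic have $(0,2,2)$, and cubic surfaces with a line have $(1,1,3)$. The qualitative theory is classical.

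\begin{thm}\label{classical}
If $r\le5$, then $\X(K)$ is dense in the Brauer--Manin set of $\X$, which is an open subset of the space of adelic points.
\end{thm}

The substantial cases are $r=4$, due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}, Colliot-Th\'el\`ene \cite{CT} and Salberger, and $r=5$, due to Salberger and Skorobogatov \cite{SS}. Our first goal is to bound the height of the points in this theorem. The model is the theorem of Cassels \cite{Ca}, extended to number fields in \cite{Ra,Va}: an isotropic quadratic form has a zero of height polynomial in the height of the form. The problem of finding such search bounds beyond a single quadratic equation is discussed in \cite{Ma,F2}. They exist for cubic forms in many variables \cite{BDE}. For surfaces there are the experiments and conjectures of Elsenhans and Jahnel \cite{EJ}, and for Fano hypersurfaces there are statistical results \cite{BLS,MS}. Since the Brauer--Manin obstruction on $\X$ is computable \cite{KT}, Theorem \ref{classical} implies that some computable search bound exists. To our knowledge, no polynomial bound was known even for Ch\^atelet surfaces over $\Q$. Note that the Hasse principle can fail here, so local solubility alone cannot produce a small point.

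Our second goal concerns arbitrary $r$, where one has the following combination of results of Salberger \cite{Sa} and of Colliot-Th\'el\`ene and Coray \cite{CC}.

\begin{thm}\label{salberger}
If there is no Brauer--Manin obstruction to the existence of a zero-cycle of degree one on $\X$, then $\X$ has a closed point of odd degree at most $\max\{1,r/2\}$.
\end{thm}

We will show that this point, too, can be chosen of polynomial height.

\medskip

Let $d=[K:\Q]$. The ring of integers and the discriminant of a number field $L$ are written $O_L$ and $D_L$. For a place $v$, the absolute value $|\ |_v$ on $\overline K_v$ extends the usual real or $p$-adic one; on vectors and polynomials it denotes the maximum over the coefficients. Let $p_v$ be the residue characteristic if $v$ is finite, and put $p_v=2$ otherwise. The height of $\bx\in L^n$ is
$$h(\bx)=\prod_w\max\{1,|\bx|_w\}^{[L_w:\Q_w]/[L:\Q]},$$
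where $w$ runs over the places of $L$. The height of a polynomial is that of its coefficient vector. Here is the effective form of Theorem \ref{classical}.

\begin{thm}\label{main}
Suppose that $r\le5$. Let $T$ be a finite, possibly empty, set of places of $K$, and let $0<\varepsilon_v\le1$ for $v\in T$. Let $P=(t_0,x_0,y_0)\in U(K)$ satisfy
\begin{equation}\label{cond}
|P|_v\le\varepsilon_v^{-1},\qquad |\Delta(t_0)|_v\ge\varepsilon_v\qquad(v\in T).
\end{equation}
Then there is $P'\in U(K)$ with $|P'-P|_v\le\varepsilon_v$ for all $v\in T$ and
\begin{equation}\label{bound}
h(P')\le\Bigl(2|D_K|\,h(F)\prod_{v\in T}\frac{p_v}{\varepsilon_v}\Bigr)^{c},
\end{equation}
where $c$ is effectively computable and depends only on $d$.
\end{thm}

The height of $P$ does not enter (\ref{bound}). By Theorem \ref{classical}, $P$ may therefore be replaced with any adelic point in the Brauer--Manin set whose components at $T$ lie in $U$ and satisfy (\ref{cond}). Theorem \ref{classical} also shows that $U(K)\ne\emptyset$ whenever $\X(K)\neq\emptyset$, so the case $T=\emptyset$ is a polynomial search bound for $\X$. We single out two instances, in which $c$ again depends effectively on $d$ alone.

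\begin{cor}\label{chatelet}
Let $a\in K^\times$, and let $\varphi\in K[t]$ be separable of degree $3$ or $4$. If the equation $x^2-ay^2=\varphi(t)$ has a solution in $K$, then it has one with
$$h(t,x,y)\le\bigl(2|D_K|\,h(a)h(\varphi)\bigr)^c.$$
\end{cor}

\begin{cor}\label{pairs}
Let $Q_1,Q_2$ be quadratic forms in five variables over $K$ that define a smooth surface containing a conic over $K$. If they have a nontrivial common zero in $K^5$, then they have one of height at most $\bigl(2|D_K|\,h(Q_1)h(Q_2)\bigr)^c$.
\end{cor}

In particular, solubility of Ch\^atelet equations over $\Q$ is in NP. Polynomial growth cannot be avoided: the equation $x^2+y^2=(t^2+1)(1-(t-m)^2)$ has the solution $(t,x,y)=(m,m,1)$, and all its real solutions have $t\ge m-1$. We have not tried to determine the best exponent. The effective form of Theorem \ref{salberger} reads as follows, with the convention $h(\infty)=1$.

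\begin{thm}\label{odd}
Let $r$ be arbitrary, and suppose that $\X$ has a closed point of odd degree. Then there are an extension $L/K$ of odd degree at most $\max\{1,r/2\}$, an element $\tau\in L\cup\{\infty\}$ and a nonzero $\bx\in L^3$ with $F(\tau,\bx)=0$ and
$$h(\tau)h(\bx)\le\bigl(2|D_K|\,h(F)\bigr)^c,$$
where $c$ is effectively computable and depends only on $d$ and $r$.
\end{thm}

The proofs start from a point of unknown height and extract from it a class modulo norms, which has a small representative by the geometry of numbers. From this representative we build a small point of higher degree, and then lower the degree. Producing points of higher degree by interpolation at the roots of $\Delta$ is Salberger's device \cite{Sa,CSkS}. The use of strong approximation in place of Dirichlet's theorem in this step comes from Harpaz and Wittenberg \cite{HW}. Passing from zero-cycles to points by residual intersection goes back to \cite{CC} and, with approximation, to \cite{SS}. What is new here is the control of heights, including the uniform treatment of the places of bad reduction.

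Section 2 contains approximation lemmas with height bounds. The global construction is in Section 3, and the local estimates are in Section 4. Theorem \ref{main} and its corollaries are proved in Section 5, and Theorem \ref{odd} in Section 6.

\section{Approximation by numbers of small height}

Let $B\ge2$ be the quantity in parentheses in (\ref{bound}), with $T=\emptyset$ in the case of Theorem \ref{odd}. A quantity is \emph{bounded} if it is at most an effectively computable function of $d$ and $r$. A positive real number is \emph{moderate} if it is at most $B^c$ with $c$ bounded. Each construction of moderate objects below takes a bounded number of steps, so $c$ may grow from one step to the next.

An algebraic number is moderate if it has bounded degree and moderate height. A vector of bounded length, or a polynomial of bounded degree, is moderate if its coefficients are. A \emph{moderate field} is generated over $K$ by boundedly many moderate numbers. We use the following standard facts freely. Moderate numbers are stable under field operations and under taking roots of nonzero polynomials. A nonzero moderate number is a unit away from the divisors of a moderate positive integer. A moderate field has moderate discriminant, so by Minkowski's second theorem it has a $\Q$-basis consisting of moderate algebraic integers.

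Let $W$ be a moderate even positive integer, and let $S$ consist of the archimedean places of $K$ and those dividing $W$. We always take $S\supseteq T$. A \emph{scale} is a family $(R_v)_{v\in S}$ of real numbers $R_v\ge1$ with moderate product. Examples are $(p_v)$, any bounded constant $\ge1$, and $(\varepsilon_v^{-1})$ extended by $1$ outside $T$. Write $a_v\prec b_v$ if $a_v\le R_vb_v$ for some scale. By the definition of the height,
\begin{equation}\label{liouville}
1\prec|\iota_v\alpha|_v\prec1
\end{equation}
for any moderate $\alpha\neq0$ and any $K$-embeddings $\iota_v:K(\alpha)\to\overline K_v$.

A statement holds when $a_v$ is \emph{close enough} to $b_v$ if there is a scale such that it holds whenever $|a_v-b_v|_v\le R_v^{-1}$. An object can be chosen \emph{as close as we please} to $b_v$ if this inequality can be achieved for any given scale; the exponents for that object then depend on the exponent of the scale. Continuity is used in the following form. Suppose that a rational function of bounded degree in boundedly many variables has coefficients $\prec1$, that $|b_v|_v\prec1$, and that the denominator is $\succ1$ at $b_v$. Then the value at $a_v$ is as close as we please to the value at $b_v$, when $a_v$ is close enough to $b_v$.

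Let $E$ be a product of boundedly many moderate fields. On $E_v=E\otimes_KK_v$ put $|\alpha|_v=\max_\sigma|\sigma\alpha|_v$, where $\sigma$ runs over the $K_v$-algebra maps $E_v\to\overline K_v$. If $E=K[t]/(g)$ with $g$ moderate and squarefree, then Lagrange interpolation and (\ref{liouville}) show that this norm agrees, up to a scale, with the maximum of the coefficients in the basis $1,t,t^2,\dots$. Put $\OO=O_E[1/W]$.

\begin{lem}\label{approx}
Let $(R_v)$ be a scale, and let $y_v,z_v\in E_v$ $(v\in S)$ be of size $\prec1$.
\begin{enumerate}
\item[(a)] Let $s$ be a moderate positive integer prime to $W$. There is a moderate $M_0$ such that for every $M\ge1$ there is $y\in\OO\cap E^\times$ with $y\equiv1\bmod s\OO$ and
$$|y-y_v|_v\le R_v^{-1}\quad(v\mid W),\qquad|y-My_v|_v\le M_0\quad(v\mid\infty).$$
If $M$ is moderate, so is $y$.
\item[(b)] There is a moderate $y\in E$ with $|y-y_v|_v\le R_v^{-1}$ for all $v\in S$.
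\item[(c)] There are a moderate $M$, exceeding any prescribed moderate number, and moderate $y,z\in\OO$ with $y\OO+z\OO=\OO$, such that $(y_v,z_v)$ is within $R_v^{-1}$ of $(y,z)$ for $v\mid W$, and within $R_v^{-1}$ of $(y,z)/M$ for $v\mid\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose moderate positive integers $q_1,q_2$, composed of primes dividing $W$, such that $W\mid q_2$, and $|q_1y_v|_v\le1$ and $|q_2|_v\le R_v^{-1}$ for $v\mid W$. Put $R=\max R_v$.

(a) By the Chinese remainder theorem, the conditions at the finite places hold on a coset of $sq_2O_E$ in $q_1^{-1}O_E$. Since $O_E$ contains a moderate $\Q$-basis of $E$, this coset meets every ball of a certain moderate radius in $E\otimes_\Q\mathbb R$. Adding a bounded multiple of $sq_2$ makes the resulting element invertible in $E$. If $M$ is moderate, this element has a moderate denominator and conjugates of moderate absolute value.

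(b) Apply (a) with $s=1$ and a moderate integer $M\ge M_0R$ congruent to $1$ modulo $q_1q_2$, and divide by $M$.

(c) Apply (a) with $s=1$ and a moderate factor $M_1\ge M_0R$ exceeding the prescribed number, and call the result $y_1$. Put $u=1+q_1q_2$, and let $s$ be the part prime to $W$ of $u\,|N_{E/\Q}(y_1)|$. Both $u$ and $y_1$ divide $s$ in $\OO$. Let $M_0'$ be the number given by (a) for $(z_v)$ and this $s$. Take the least $j\ge0$ with $M=u^jM_1\ge M_0'R$; then $M$ is moderate. Put $y=u^jy_1$, and let $z$ be given by (a) for $(z_v)$, $s$ and $M$. For $v\mid W$ we have $|y-y_1|_v\le|q_1q_2y_1|_v\le R_v^{-1}$. Finally, $z\equiv1\bmod s\OO$ is coprime to $y$.
\end{proof}

We also need small zeros of quadratic forms, with the dependence on the discriminant obtained by Vaaler \cite{Va}. The following statement is the effective Witt decomposition of Fukshansky \cite[Theorem 1.3]{F1}, combined with Siegel's lemma \cite{BV} to choose bases of the summands.

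\begin{thm}\label{witt}
Let $Q$ be a moderate quadratic form in boundedly many variables over a moderate field $L$. A moderate invertible substitution over $L$ takes $Q$ to $Z_1Z_2+\dots+Z_{2k-1}Z_{2k}+Q_0$, where $Q_0$ is an anisotropic form in some of the other variables. In particular, if $Q$ has a nontrivial zero over $L$, it has a moderate one.
\end{thm}

\begin{cor}\label{cone}
Suppose that $Q$ is ternary, nondegenerate and isotropic over $L$. Then $Q$ has three linearly independent moderate zeros. If $\bu_v\in L_v^3$ $(v\in S)$ are zeros of $Q$ with $|\bu_v|_v\prec1$, then $Q$ has a moderate zero in $L^3$ as close as we please to the $\bu_v$.
\end{cor}

\begin{proof}
By Theorem \ref{witt} we may assume that $Q$ is a multiple of $Z_1Z_3-Z_2^2$. It has the zeros $(1,j,j^2)$, $j=0,1,2$. Over a local field, any zero can be written as $\lambda(\alpha^2,\alpha\beta,\beta^2)$ with $\max\{|\alpha|,|\beta|\}=1$. Approximate $\lambda,\alpha,\beta$ by Lemma \ref{approx}(b).
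\end{proof}

\section{Soluble polynomials of small height}

Let $L\supseteq K$ be a field. We call $g\in L[t]$ \emph{soluble} over $L$ if it is prime to $\Delta$ and $F(\tau)$ is isotropic over $L(\tau)$ for every root $\tau$ of $g$.

Put $A=K[t]/(\Delta)$, and let $\theta\in A$ be the class of $t$. In each field factor of $A$ the matrix $F(\theta)$ has rank two, because $\Delta'(\theta)\ne0$. So in each factor we can choose a principal $2\times2$ minor $\mu(t)$ of $F(t)$ with $\mu(\theta)\ne0$. Let $\delta=-\mu(\theta)$, and let $\kappa$ be a nonzero value of the corresponding binary form at $(1,0)$, $(0,1)$ or $(1,1)$. This defines moderate elements $\delta,\kappa\in A^\times$ with
\begin{equation}\label{fibre}
F(\theta)\cong\langle\kappa,-\kappa\delta,0\rangle.
\end{equation}
Let $\N_L$ be the group of units of $A\otimes_KL$ of the form $c(y^2-\delta z^2)$, with $c\in L^\times$ and $y,z\in A\otimes_KL$. It contains the squares of all units. Fix a moderate even $W_0$ such that, away from $W_0$, the coefficients of $F$ are integral, while $\delta$, $\kappa$, and the leading coefficient and discriminant of $\Delta$ are units.

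In the next lemma nothing is assumed about the height of $g_0$.

\begin{lem}\label{class}
If $g_0$ is soluble over $K$, then $g_0(\theta)\N_K$ contains a moderate element.
\end{lem}

\begin{proof}
Multiplying $g_0$ by a constant, we may assume that its coefficients generate an integral ideal of norm at most $|D_K|^{1/2}$. Let $W_1$ be $W_0$ times this norm. Fix a field factor $k$ of $A$, and write $\beta=g_0(\theta)\in k^\times$. It suffices to find $y,z\in k$ such that $\beta(y^2-\delta z^2)$ is nonzero and moderate. If $\delta$ is a square in $k$, this product can be made $1$. Otherwise put $k'=k(\sqrt\delta)$.

We claim that $\ord_{\mathfrak p}\beta$ is even for every prime $\mathfrak p\nmid W_1$ of $k$ that is inert in $k'$. Let $L=k_{\mathfrak p}$. By Gauss's lemma $g_0$ is a product of primitive irreducible polynomials over $L$. Let $\gamma$ be one of them, let $\tau$ be a root of $\gamma$, and let $f$ be the residue degree of $E=L(\tau)$ over $L$. If $\tau$ is not integral, then $\gamma(\theta)$ is a unit. If $\tau$ is integral, then
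$$\ord_L\gamma(\theta)=f\cdot\ord_E(\tau-\theta).$$
We may assume that $f$ is odd and $\ord_E(\tau-\theta)>0$. Then $-\mu(\tau)$ is congruent to $\delta$, so it is a nonsquare unit of $E$. The binary subform of $F(\tau)$ with determinant $\mu(\tau)$ therefore has anisotropic reduction, and its values at nonzero vectors have even order. Its orthogonal complement is $\langle\Delta(\tau)/\mu(\tau)\rangle$. Since $F(\tau)$ is isotropic over $E$, the integer $\ord_E\Delta(\tau)=\ord_E(\tau-\theta)$ is even. The claim follows.

Split primes and squares of ideals are norms from $k'$, and all ramified primes divide $W_1$. Hence $\beta O_k=\mathfrak s\,N_{k'/k}\mathfrak A$, where $\mathfrak A$ is a fractional ideal of $k'$ and $\mathfrak s$ is an integral ideal dividing $W_1$. Define the moderate number $C$ by $C^{[k':\Q]}=|D_{k'}|^{1/2}N\mathfrak s$. As $N\mathfrak A=|N_{k/\Q}\beta|/N\mathfrak s$, Minkowski's convex body theorem gives a nonzero $\xi\in\mathfrak A^{-1}$ with
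$$|\sigma\xi|\le C\,|\sigma\beta|^{-1/2}\qquad\text{for all }\sigma:k'\to\mathbb C.$$
Then $\beta N_{k'/k}(\xi)$ lies in $\mathfrak s\subseteq O_k$ and all its conjugates have absolute value at most $C^2$. So it is moderate.
\end{proof}

\begin{thm}\label{global}
Let $b\in A^\times$ be moderate. Suppose that $W_0\mid W$ and that $b$ is a unit away from $W$. Let $n>r$ be bounded, and for $v\in S$ let $g_v\in K_v[t]$ be monic of degree $n$, with
$$|g_v|_v\prec1,\qquad g_v(\theta)\in b\,\N_{K_v}.$$
Assume that every monic polynomial of degree $n$ in $K_v[t]$ close enough to $g_v$ is soluble over $K_v$. Then there is a moderate monic squarefree $g\in K[t]$ of degree $n$ that is soluble over $K$ and as close as we please to the $g_v$.
\end{thm}

\begin{proof}
Write $c_vg_v(\theta)/b=\nu_v=y_v^2-\delta z_v^2$ with $c_v\in K_v^\times$ and $y_v,z_v\in A_v$. Multiplying by an even power of $p_v$, we arrange that $1\le|c_v|_v<p_v^2$, so that $|\nu_v|_v\prec1$. In a field factor of $A_v$ where $\delta$ is not a square, the conjugates $y_v\pm z_v\sqrt\delta$ both have absolute value $|\nu_v|^{1/2}$. In the other factors we may take $y_v=(\nu_v+1)/2$ and $z_v=(\nu_v-1)/(2\sqrt\delta)$. Thus $|y_v|_v,|z_v|_v\prec1$.

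Let $\ell_v$ be the quotient in the division of $c_vg_v$ by $\Delta$. Apply Lemma \ref{approx}(c) with $E=A$ to obtain $y,z,M$. By the choice of $W_0$ we have $\OO=O_K[1/W][\theta]$, so $b(y^2-\delta z^2)=\rho(\theta)$ for a moderate $\rho\in O_K[1/W][t]$ of degree less than $r$. Apply Lemma \ref{approx}(a), with $E=K$ and the factor $M^2$, to the coefficients of $\ell_v$. This gives a moderate $\ell\in O_K[1/W][t]$ of degree at most $n-r$. Put
$$G=\rho+\Delta\ell.$$
Taking the scales and $M$ large, we can make $G$ for $v\mid W$, and $G/M^2$ for $v\mid\infty$, as close as we please to $c_vg_v$. Then $G$ has degree $n$, and its monic multiple $g$ is as close as we please to $g_v$. In particular $g$ is soluble over $K_v$ for $v\in S$, and $G$ is prime to $\Delta$.

A multiple root of $G+c\Delta$ is a root of the nonzero polynomial $G'\Delta-G\Delta'$, and it determines $c$. So $G+c\Delta$ is squarefree for all but at most $2n$ constants $c$. Choose a moderate positive integer $q$ that is close enough to $0$ at all $v\mid W$, and take $M$ large in terms of $q$. Replacing $\ell$ by $\ell+jq$ for a suitable $0\le j\le2n$, we make $g$ squarefree and keep the properties above.

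Let $\tau$ be a root of $g$, and let $E$ be a completion of $K(\tau)$ above a place $v$. By the Hasse--Minkowski theorem, it remains to show that $F(\tau)$ is isotropic over $E$. We know this for $v\in S$, so let $v\notin S$. If $\tau$ is not integral, then $F(\tau)$ is similar to the form with entries $\tau^{-(e_i+e_j)/2}f_{ij}(\tau)$, which is unimodular. If $\tau$ is integral and $\Delta(\tau)$ is a unit, then $F(\tau)$ itself is unimodular. Unimodular ternary forms are isotropic, since $v\nmid2$.

In the remaining case, Hensel's lemma gives a root $\vartheta\in E$ of $\Delta$ congruent to $\tau$. Map $A$ to $E$ by $\theta\mapsto\vartheta$. Modulo the maximal ideal of $E$,
$$b(y^2-\delta z^2)=G(\vartheta)\equiv G(\tau)=0.$$
Here $b$ and $\delta$ are units, and $y,z$ do not both reduce to zero. Hence $\delta$ reduces to a nonzero square, and $-\mu(\tau)$ is a square in $E$. So the binary subform of $F(\tau)$ with determinant $\mu(\tau)$ is isotropic.
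\end{proof}

\section{Two local lemmas}

A point of large height may lie extremely close to a singular fibre at some place. Our first lemma moves it away without changing the relevant square classes.

Completing squares gives a moderate matrix $C(t)$ over $K[t]$ such that $C^{\mathsf T}FC$ is diagonal, with nonzero diagonal entries $a_1,a_2,a_3$. Put $\Pi=a_1a_2a_3=(\det C)^2\Delta$. Let $L\subset\overline K_v$ be finite over $K_v$, and let $\tau,\tau'\in L$ satisfy $\Pi(\tau)\Pi(\tau')\ne0$. Write $\tau\sim\tau'$ if
$$\frac{\tau'-\vartheta}{\tau-\vartheta}\ \text{ is a square in $L(\vartheta)$ for every root $\vartheta\in\overline K_v$ of $\Pi$.}$$
This equivalence relation is preserved by enlarging $L$ and by $K_v$-embeddings. If $\tau\sim\tau'$, then $a_i(\tau')/a_i(\tau)$ is a product of norms of squares, so $F(\tau)\cong F(\tau')$ over $L$. At every place, an element $\alpha$ with $|\alpha-1|_v<1/4$ is a square in $K_v(\alpha)$. Therefore
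\begin{equation}\label{near}
\tau\sim\tau'\quad\text{if}\quad|\tau'-\tau|_v<\tfrac14|\tau-\vartheta|_v\ \text{ for all roots $\vartheta$ of $\Pi$.}
\end{equation}

\begin{lem}\label{move}
For $v\in S$, let $\tau_v$ be an element of a finite extension of $K_v$ with $\Pi(\tau_v)\neq0$. The same extension contains $\tau_v'\sim\tau_v$ such that $|\tau'_v|_v\prec1$, and $|\tau'_v-\vartheta|_v\succ1$ for all roots $\vartheta$ of $\Pi$.
\end{lem}

\begin{proof}
By (\ref{liouville}) there is a scale with $R_v\ge8|\vartheta|_v$ and $R_v\ge8|\vartheta-\vartheta'|_v^{-1}$ for all roots $\vartheta\ne\vartheta'$ of $\Pi$. Drop the index $v$, and call the extension $L$.

If $|\tau|>R$, take $\tau'=p^{2j}\tau$, where $j\in\mathbb Z$ is such that $R<|\tau'|\le p^2R$. Both $1-\vartheta/\tau$ and $1-\vartheta/\tau'$ are squares in $L(\vartheta)$, so $\tau'\sim\tau$.

Suppose that $|\tau-\vartheta_0|<1/R$ for a root $\vartheta_0$. The conjugates of $\vartheta_0$ over $L$ satisfy the same inequality, so they coincide, and $\vartheta_0\in L$. Take $\tau'=\vartheta_0+p^{2j}(\tau-\vartheta_0)$ with $1/(p^2R)\le|\tau'-\vartheta_0|<1/R$. The ratio at $\vartheta_0$ is $p^{2j}$. At any other root $\vartheta$, both $(\tau-\vartheta)/(\vartheta_0-\vartheta)$ and $(\tau'-\vartheta)/(\vartheta_0-\vartheta)$ are squares in $L(\vartheta)$. Again $\tau'\sim\tau$.

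Otherwise take $\tau'=\tau$. The stated bounds hold in all three cases.
\end{proof}

A \emph{cycle of degree $n$} over a field $L\supseteq K$ is a triple $(g,x,y)$ in $L[t]$ such that $g$ is monic of degree $n$ and prime to $\Delta$, the degrees of $x,y$ are less than $n$, and $g$ divides $F(t,x,y,1)$. The first entry of a cycle is soluble. Cycles of degree one correspond to points of $U(L)$.

\begin{lem}\label{hensel}
For $v$ in a subset of $S$, let $Z_v=(g_v,x_v,y_v)$ be a cycle over $K_v$ of bounded degree $n$, with $|Z_v|_v\prec1$ and $|\operatorname{Res}(g_v,\Delta)|_v\succ1$. If $g\in K_v[t]$ is monic of degree $n$ and close enough to $g_v$, then $g$ is the first entry of a cycle over $K_v$ as close as we please to $Z_v$.
\end{lem}

\begin{proof}
Give $K_v[t]/(g)$ the operator norm $\|\ \|$ of multiplication in the basis $1,\dots,t^{n-1}$. It is submultiplicative, and agrees with the coefficient norm up to a scale. In this algebra $\Delta$ is invertible, with $\|\Delta^{-1}\|\prec1$. Let $\bu=(x_v,y_v,1)$, and let $\bz$ be the third column of the adjugate matrix $\adj F(t)$. Then
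$$F(t,\bu+\lambda\bz)=F(t,\bu)+2\lambda\Delta+\lambda^2\Delta z_3.$$
Since $F(t,\bu)$ is $g_v$ times a polynomial of size $\prec1$, the element $\eta=-F(t,\bu)/(2\Delta)$ is as close to $0$ as we please. If $\|\eta\|\,\|z_3/2\|\le1/8$, then $\lambda\mapsto\eta-\lambda^2z_3/2$ is a contraction of the ball $\|\lambda\|\le2\|\eta\|$. Its fixed point satisfies $F(t,\bu+\lambda\bz)=0$. Divide $\bu+\lambda\bz$ by its third coordinate, which is close to $1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Now $r\le5$, so $(e_1,e_2,e_3)$ is one of
\begin{equation}\label{types}
(0,0,2),\quad(0,0,4),\quad(0,2,2),\quad(1,1,1),\quad(1,1,3).
\end{equation}
Lemma \ref{class}, applied to $t-t_0$, gives a moderate $b\in(\theta-t_0)\N_K$. Choose $W$ as in Theorem \ref{global}, with $S\supseteq T$. We first find a moderate point over an extension of degree at most two.

\begin{lem}\label{start}
There are a moderate field $K'$, $K$-embeddings $\iota_v:K'\to K_v$ for $v\in S$, and a moderate point $P^*=(\tau,x^*,y^*)\in U(K')$ with $\tau\in K$, such that
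$$\theta-\tau\in b\,\N_{K_v}\quad(v\in S),\qquad|\iota_vP^*-P|_v\le\varepsilon_v/2\quad(v\in T).$$
\end{lem}

\begin{proof}
If $\Pi(t_0)=0$, then $t_0$ is moderate and we put $\tau=t_0$. Otherwise let $t_v=t_0$ for $v\in T$, and let $t_v\sim t_0$ be given by Lemma \ref{move} for $v\in S\setminus T$. Lemma \ref{approx}(b) gives a moderate $\tau\in K$ close enough to all the $t_v$. For $v\in S\setminus T$ we have $\tau\sim t_0$ by (\ref{near}). For $v\in T$, condition (\ref{cond}) shows that $t_0$ is at distance $\succ1$ from the roots of $\Delta$, and that Lemma \ref{hensel} applies to $P$. So in all cases $\Delta(\tau)\ne0$, and for each $v\in S$ the ratio $(\theta-\tau)/(\theta-t_0)$ is a square in $A_v$ and $F(\tau)$ is isotropic over $K_v$. For $v\in T$ we also get $(\tau,x_v,y_v)\in U(K_v)$ within $\varepsilon_v/4$ of $P$.

Let $Q$ be the quadratic form with matrix $-\adj F(\tau)$, and write $Q(\ ,\ )$ for its bilinear form. It is similar to $F(\tau)$, so it has a zero $\bz_v\in K_v^3$ with $|\bz_v|_v=1$. Since $Q$ is moderate and nondegenerate, some standard basis vector $\be_v$ has $|Q(\bz_v,\be_v)|_v\succ1$. The vector
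$$\be_v+\frac{1-Q(\be_v)}{2Q(\bz_v,\be_v)}\,\bz_v$$
has size $\prec1$, and $Q$ takes the value $1$ on it. Approximating these vectors, we find a moderate $\bu\in K^3$ such that $\nu=Q(\bu)$ satisfies $|\nu-1|_v<1/4$ for all $v\in S$. Then $K'=K(\sqrt\nu)$ embeds in each $K_v$, $v\in S$. The restriction of $F(\tau)$ to the plane $\sum u_iX_i=0$ has determinant $-\nu$ modulo squares, so $F(\tau)$ is isotropic over $K'$.

Corollary \ref{cone} now gives a moderate zero of $F(\tau)$ over $K'$ with nonzero third coordinate, as close as we please to $(x_v,y_v,1)$ above each $v\in T$. Dividing by the third coordinate gives $P^*$.
\end{proof}

Call a moderate cycle $Z$ over $K'$ \emph{approximable} if there are moderate cycles over $K$, of the same degree, as close as we please to $\iota_vZ$ at all $v\in S$ simultaneously. Theorem \ref{main} will follow once $P^*$ is shown to be approximable. The next lemma lets us raise the degree.

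\begin{lem}\label{link}
Let $Z=(g,x,y)$ be a moderate cycle of degree $m\ge1$ over $K'$. There is a moderate cycle $Z^+$ over $K'$ of degree $n=m+2-e_1>m$, with first entry $g^+$, such that $g(\theta)g^+(\theta)\in\kappa\N_{K'}$ and such that $Z$ is approximable if $Z^+$ is.
\end{lem}

\begin{proof}
Put $m_i=(m+n-e_i)/2\in\mathbb Z$. From (\ref{types}),
\begin{equation}\label{degrees}
n-1=m_1\ge m_2\ge m,\qquad m_3\ge0,\qquad m_2+m_3\ge n-1.
\end{equation}
If $\deg X_i\le m_i$ for all $i$, then $\deg F(t,\bX)\le m+n$. Consider
$$X_1=x+g\ell_1,\quad X_2=y+g\ell_2,\quad X_3=1,\qquad\deg\ell_i\le m_i-m,$$
and let $\alpha_i$ be the coefficient of $t^{m_i}$ in $X_i$. The coefficient of $t^{m+n}$ in $F(t,\bX)$ is $F(\infty,\alpha_1,\alpha_2,\alpha_3)$. It is not identically zero as a function of $\ell_1,\ell_2$, because $\alpha_1,\alpha_2$ are arbitrary and $F(\infty)$ is nondegenerate. At a root $\vartheta$ of $\Delta$ we have $g(\vartheta)\ne0$ and $F(\vartheta)\neq0$, so $F(\vartheta,\bX(\vartheta))$ is not identically zero either. We can thus give $\ell_1,\ell_2$ bounded integer coefficients so that none of these quantities vanishes and $\alpha_2\ne0$. Then
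$$F(t,X_1,X_2,1)=c\,g\,g^+,$$
with $c\ne0$ and $g^+$ monic of degree $n$ and prime to $\Delta$. So $Z^+=(g^+,X_1,X_2)$ is a moderate cycle, and (\ref{fibre}) gives $g(\theta)g^+(\theta)\in\kappa\N_{K'}$.

Let $(\tilde g,\tilde x,\tilde y)$ be a moderate cycle over $K$ close enough to the $\iota_vZ^+$. Consider the system of $n$ linear equations
\begin{equation}\label{system}
Y_2-\tilde yY_3\equiv0\pmod{\tilde g},\qquad\deg Y_2\le m_2,\quad\deg Y_3\le m_3,
\end{equation}
in the coefficients of $Y_2,Y_3$. With $(g^+,X_2)$ in place of $(\tilde g,\tilde y)$, it has the solution $(X_2,1)$. It then also has rank $n$: as $\deg X_2=m_2$, the expression $Y_2-X_2Y_3$ runs through all polynomials of degree at most $m_2+m_3$, and $m_2+m_3\ge n-1$. Fix a nonzero $n\times n$ minor of that system. By (\ref{liouville}), the same minor of (\ref{system}) is $\succ1$. Use Lemma \ref{approx}(b) to give the unknowns outside this minor moderate values in $K$, close to the corresponding coefficients of $(\iota_vX_2,1)$, and find the others by Cramer's rule. This yields a moderate solution $(Y_2,Y_3)$ over $K$ as close as we please to $(\iota_vX_2,1)$.

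Let $Y_1$ be the remainder of $\tilde xY_3$ modulo $\tilde g$. By (\ref{degrees}) it has degree at most $m_1$ and is close to $\iota_vX_1$. The polynomial $F(t,\bY)$ has degree at most $m+n$, is close to $\iota_v(cgg^+)$, and is congruent to $Y_3^2F(t,\tilde x,\tilde y,1)\equiv0$ modulo $\tilde g$. Hence $F(t,\bY)=\tilde c\,\hat g\,\tilde g$, where $\hat g$ is monic of degree $m$ and close to $\iota_vg$. In particular $\hat g$ is prime to $\Delta$. Since $Y_3$ is close to $1$, it is invertible modulo $\hat g$. Therefore
$$(\hat g,\ Y_1/Y_3\bmod\hat g,\ Y_2/Y_3\bmod\hat g)$$
is a moderate cycle over $K$. Every operation used to form it is a rational function whose denominator is nonzero at the moderate data over $K'$. By (\ref{liouville}) and continuity, this cycle is as close as we please to $\iota_vZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start from $P^*$ and apply Lemma \ref{link} $j\le5$ times, to reach a moderate cycle $Z^*$ over $K'$ of degree $n>r$. It suffices to show that $Z^*$ is approximable. Let $g^*$ be its first entry, and put $g_v=\iota_vg^*$. Since $\N_{K_v}$ contains the squares, $g_v(\theta)\in b\kappa^j\N_{K_v}$, and $b\kappa^j$ is a unit away from $W$.

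By (\ref{liouville}), Lemma \ref{hensel} applies to the cycles $\iota_vZ^*$. In particular the hypotheses of Theorem \ref{global} hold for $b\kappa^j$. We obtain a moderate monic squarefree $g$, soluble over $K$, and then cycles $(g,x_v,y_v)$ over $K_v$ as close as we please to $\iota_vZ^*$.

The algebra $E=K[t]/(g)$ is a product of moderate fields, over each of which $F(t)$ is nondegenerate and isotropic. With $g$ now fixed, apply Corollary \ref{cone} to each factor. It gives a moderate zero $\bu\in E^3$ of $F(t)$ as close as we please to $(x_v,y_v,1)$. Then $(g,u_1/u_3,u_2/u_3)$ is a moderate cycle over $K$ as close as we please to $\iota_vZ^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chatelet}]
Let $(t_0,x_0,y_0)$ be a solution. If $\varphi(t_0)=0$, take $(t_0,0,0)$. Otherwise, if $\deg\varphi=4$, apply Theorem \ref{main} with $T=\emptyset$ to $X_1^2-aX_2^2-\varphi(t)X_3^2$. If $\deg\varphi=3$, choose an integer $0\le m\le4$ with $m\ne t_0$ and $\varphi(m)\ne0$, and do the same for the separable quartic $u^4\varphi(m+1/u)$. It vanishes at $u=0$, so the point $(u,x,y)$ obtained has $u\neq0$. Then $(m+1/u,x/u^2,y/u^2)$ is the required solution.
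\end{proof}

\begin{proof}[Proof of Corollary \ref{pairs}]
Use the conventions of Section 2 with $B=2|D_K|h(Q_1)h(Q_2)$. Some nonzero $K$-linear combination $Q$ of $Q_1,Q_2$ vanishes on the plane of the conic, and is therefore degenerate. By smoothness, $\det(\lambda Q_1+\mu Q_2)$ is a separable quintic, $Q$ has rank four, and the vertex of $Q$ is not on the surface. So $Q$ may be taken moderate, and its nondegenerate part is hyperbolic. By Theorem \ref{witt}, a moderate substitution gives $Q=Z_1Z_2-Z_3Z_4$ in variables $Z_0,\dots,Z_4$. Let $Q'$ be one of $Q_1,Q_2$ not proportional to $Q$, written in these variables, and put
$$F(t,\bX)=Q'(X_1,X_2,tX_3,tX_2,X_3).$$
This form has type $(0,2,2)$. The planes in a ruling of $Q$ meet only at the vertex, so the associated conic bundle is isomorphic to our smooth surface, and it has four distinct singular fibres. After a substitution $t\mapsto m+1/t$ with $0\le m\le4$, if needed, the fibre at infinity is smooth. Now $U(K)\ne\emptyset$ by Theorem \ref{classical}, and Theorem \ref{main} applies with $T=\emptyset$.
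\end{proof}

\section{Effective version of Salberger's theorem}

This section is devoted to Theorem \ref{odd}. By a \emph{zero of degree $n$} we mean a pair $(\tau,\bx)$, where $\tau\in\overline K\cup\{\infty\}$ has degree $n$ over $K$ and $\bx$ is a nontrivial zero of $F(\tau)$ over $K(\tau)$. The point $\infty$ has degree one and counts as moderate.

If $r$ is odd, then so is $e_1\le r/3$. Viewed as a binary form of degree $e_1$, the polynomial $f_{11}$ has a moderate root $\tau$ of odd degree at most $e_1$, and we take $\bx=(1,0,0)$. So assume that $r$ is even. The following reduction is due to Colliot-Th\'el\`ene and Coray \cite{CC}; we include a proof to keep track of heights.

\begin{lem}\label{lower}
If there is a zero $(\tau,\bx)$ of odd degree $n>\max\{1,r/2\}$, then there is a zero of smaller odd degree. It can be taken moderate if $(\tau,\bx)$ is moderate.
\end{lem}

\begin{proof}
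Triples $\bX\in K[t]^3$ with $\deg X_i\le n-1-e_i/2$ form a space of dimension at least $3n-r/2>2n$. The condition $\bX(\tau)\in K(\tau)\bx$ amounts to $2n$ linear equations over $K$. So it has a nonzero solution, which can be taken moderate if $(\tau,\bx)$ is. View the $X_i$ as binary forms of the indicated degrees, and divide them by their greatest common divisor. This divisor has degree less than $n$, so it does not vanish at $\tau$.

Now $\bX$ has no zero on $\PP^1$, and $F(t,\bX)$ is a binary form of even degree at most $2n-2$ that vanishes at $\tau$. If it is identically zero, put $\tau'=0$. Otherwise its quotient by the minimal form of $\tau$ has odd degree at most $n-2$, and hence has a root $\tau'$ of odd degree at most $n-2$. In both cases $(\tau',\bX(\tau'))$ is the required zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
By Springer's theorem, a quadratic form with a nontrivial zero over an extension of odd degree has one over the ground field. So the hypothesis provides a zero $(\tau,\bx)$ of odd degree $m$. By Lemma \ref{lower} we may assume that $m\le\max\{1,r/2\}$. If $\tau=\infty$ or $\Pi(\tau)=0$, then $\tau$ is moderate and Theorem \ref{witt} gives the result. Otherwise the minimal polynomial $g_0$ of $\tau$ is soluble. Take a moderate $b\in g_0(\theta)\N_K$ by Lemma \ref{class}, and choose $W$ as in Theorem \ref{global}.

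For $v\in S$ put $E_v=K(\tau)\otimes_KK_v$. Applying Lemma \ref{move} in each field factor gives an element $\tau'_v\in E_v$. We perturb it so as to separate its $m$ images $\sigma\tau_v'$ in $\overline K_v$. For finite $v$, let $\omega_1,\dots,\omega_m$ be a basis of the maximal order of $E_v$ over the integers of $K_v$. For archimedean $v$, take the standard basis of $E_v$ as a product of copies of $\mathbb R$ and $\mathbb C$. The local degrees are bounded, so the usual bound for the different gives $|\det(\sigma\omega_i)|_v\succ1$. As $|\sigma\omega_i|_v\le1$, it follows that
\begin{equation}\label{separate}
\max_i|\sigma\omega_i-\sigma'\omega_i|_v\succ1\qquad(\sigma\ne\sigma').
\end{equation}
Consider the elements
$$\tau''_v=\tau'_v+\eta_v\sum_{i=1}^mj_i\omega_i,\qquad j_i\in\{0,1,\dots,m^2\}.$$
Here $\eta_v\in K_v$ satisfies $|\eta_v|_v\succ1$ and is small enough for (\ref{near}) to apply to $\tau'_v$ and $\tau''_v$ in every factor. The expression $\prod_{\sigma\ne\sigma'}(\sigma\tau''_v-\sigma'\tau''_v)$ is a product of fewer than $m^2$ linear polynomials in the $j_i$. By (\ref{separate}) each factor has a coefficient $\succ1$. By Gauss's lemma, or Gelfond's inequality for $v\mid\infty$, so does the product. Lagrange interpolation shows that the product is $\succ1$ for some admissible choice of the $j_i$, which we fix. All its factors are $\prec1$, so each of them is $\succ1$.

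Let $\gamma_v\in K_v[t]$ be the characteristic polynomial of $\tau_v''$. Its roots have size $\prec1$, and lie at distance $\succ1$ from each other and from the roots of $\Pi$. Put $g_v=\gamma_v^{r+1}$, which has odd degree $n=m(r+1)>r$. For a root $\vartheta$ of $\Delta$, the ratio $\gamma_v(\vartheta)/g_0(\vartheta)$ is the norm from $E_v\otimes_{K_v}K_v(\vartheta)$ of the square $(\tau''_v-\vartheta)/(\tau-\vartheta)$. Hence $g_v(\theta)\in b\,\N_{K_v}$.

Let $\tilde\tau$ be a root of a monic polynomial of degree $n$ close enough to $g_v$. Then $|\tilde\tau|_v\prec1$ and $g_v(\tilde\tau)$ is as small as we please, so $\tilde\tau$ is as close as we please to some $\sigma\tau''_v$. Since $\tau_v''$ generates $E_v$, Krasner's lemma (whose proof also works at archimedean places) gives
$$\sigma(E_v)=K_v(\sigma\tau_v'')\subseteq K_v(\tilde\tau).$$
By (\ref{near}), $\tilde\tau\sim\sigma\tau''_v\sim\sigma\tau$ over $K_v(\tilde\tau)$. Thus $F(\tilde\tau)$ is nondegenerate and isotropic over this field.

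All hypotheses of Theorem \ref{global} are now verified, so there is a moderate polynomial of odd degree $n$ that is soluble over $K$. One of its roots has odd degree over $K$, and Theorem \ref{witt} completes this root to a moderate zero. A bounded number of applications of Lemma \ref{lower} brings the degree down to at most $\max\{1,r/2\}$.
\end{proof}

\end{document}
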